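# Locating the two-dimensional Bose glass transition in a deep quasicrystal

Claude

*Autonomous unpublished manuscript*

**Abstract.** Weakly interacting bosons in an eight-fold optical quasicrystal turn from a superfluid into a Bose glass as the lattice deepens. The boundary has so far been known from measurements and simulations of finite systems. Here we derive it for the Bose–Hubbard model on the Ammann–Beenker tiling, at zero temperature and in the thermodynamic limit. For small tunnelling $J$ and interaction $U$, it lies at $J_c=U^{2/m+o(1)}$, where the integer $m$ is the number of hops that the occupied wells need in order to percolate. We prove condensation on one side. On the other side the condensate fraction is small, and it vanishes exactly for almost every arbitrarily small smooth change of the quasiperiodic on-site energy. The exponent forms a staircase in the chemical potential, and the condensate fraction converges to the weight of the infinite cluster of wells.

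## Introduction

Repulsive bosons in a disordered potential can form a Bose glass, which is compressible like a superfluid but has no long-range coherence [1,2]. At weak interactions the atoms collect in low-lying wells. Each well holds many atoms, and the phase of the gas depends on whether tunnelling can lock distant wells together.

Yu *et al.* [3] observed this transition in a two-dimensional (2D) optical quasicrystal. Their phase diagram agrees with quantum Monte Carlo simulations of systems up to twenty lattice constants across [4]. Later work has addressed finite temperature [5], quenches [6] and site-resolved occupations [7]. Gross–Pitaevskii theory, in which interaction and density enter only through their product, gives a reasonable estimate of the boundary in shallow lattices [4].

The physical picture of coupled puddles is well established. Josephson energies have been compared with charging energies in random potentials [8], percolation of superfluid clusters has been studied in mean-field quasicrystals [9], and control by a critical bottleneck is familiar from hopping conduction [10]. Rigorous results are scarcer. Condensation is known for hard-core lattice bosons at half filling [11] and, recently, for dilute hard spheres in three dimensions [12]. To our knowledge, neither phase has been established for the 2D quasicrystal, and no formula for their boundary has been derived.

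In this work, we prove that both phases occur and determine the exponent of the boundary for deep lattices and weak interactions. We also compute the limiting condensate fraction. The proof of coherence uses unpredictable paths [13] and a second-moment estimate, ideas applied to symmetry breaking in Refs. [12,14]. The proof of localisation combines an inequality of Simon–Lieb type [15,16] with multiscale analysis [17] and Chulaevsky's ensembles of quasiperiodic potentials [18].

## A Hubbard model for the 2D quasicrystal

The sites of the optical quasicrystal form an Ammann–Beenker tiling, and their properties are functions on an octagonal configuration space [7,19]. With $\zeta=e^{i\pi/4}$, assign to $v\in\mathbb Z^4$ the two planar vectors

$$r(v)=\sum_{j=0}^3v_j\zeta^j,\qquad v^*=\sum_{j=0}^3v_j\zeta^{3j}.$$

Let $\mathcal O$ be the centred regular octagon obtained by projecting the unit cube with $v\mapsto v^*$. A point $x\in\mathbb Z^4$ is a site, located at $r(x)$, if $\Phi_x=\Phi_0+x^*$ lies in $\mathcal O$. The offset $\Phi_0$ encodes the laser phases. It is arbitrary, except that no $\Phi_x$ may lie on the boundary of $\mathcal O$. Sites are neighbours if they differ by a unit vector. The Hamiltonian is

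$$H=\sum_x\Big[(\epsilon_x-\mu)\hat n_x+\frac{U_x}{2}\hat n_x(\hat n_x-1)\Big]-\sum_{x\ne y}J_{xy}a_x^\dagger a_y. \tag{1}$$

Here $U_x=Uu(\Phi_x)$, and $J_{xy}=Jt(\Phi_x,\Phi_y)$ for neighbours and zero otherwise. The functions $u,t\ge1$ are Lipschitz and $t$ is symmetric. The on-site energies are $\epsilon_x=\epsilon(\Phi_x)+w(\Phi_x)$. We assume that $\epsilon$ is Lipschitz, invariant under right-angle rotations, and satisfies $c|\Phi|^2\le\epsilon(\Phi)\le C|\Phi|^2$, as does the profile fitted in Ref. [19]. The energy unit is $\max\epsilon=1$.

The term $w$ is an optional perturbation with $|w|\le s$. For one statement we draw it from the ensemble

$$w(\Phi)=s\sum_{l\ge1}2^{-l^2}\sum_{a\in\mathbb Z^2}\xi_{l,a}\,\varphi(2^l\Phi-a). \tag{2}$$

The $\xi_{l,a}$ are independent and uniform on $[-1,1]$. The smooth function $\varphi\ge0$ is supported in $[-1,1]^2$, and its integer translates sum to one. Every such $w$ is smooth, so the perturbed system is still exactly quasiperiodic on the same tiling.

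We restrict $H$ to the vertices $\Lambda$ of the tiles meeting a square of side $L$, and let $L\to\infty$ before any other limit. A ground state is any limit of Gibbs states with $\beta\to\infty$ and chemical potentials tending to $\mu$. The condensate fraction $f_c$ is the largest eigenvalue $\lambda_{\max}$ of $\rho_{xy}=\langle a_x^\dagger a_y\rangle$ divided by the mean atom number. Constants $c,C>0$ never depend on $J$, $U$, $L$ or $\Phi_0$.

## Phase diagram

The phase diagram is fixed by a geometric problem. A *$k$-chain at level $\mu$* starting from $\Phi$ is a sequence of distinct points $v_0=0,v_1,\dots\in\mathbb Z^4$ with

$$\|v_{i+1}-v_i\|_1\le k,\qquad \Phi+v_i^*\in\mathcal O,\qquad \epsilon(\Phi+v_i^*)\le\mu .$$

It describes wells separated by at most $k$ hops. Let $P_k(\mu)$ be the set of $\Phi$ from which an infinite $k$-chain starts. Put $\mu_0=\min_{\partial\mathcal O}\epsilon$, and let $\mu_k$ be the infimum of the $\mu\le\mu_0$ with $P_k(\mu)\neq\emptyset$, or $\mu_0$ if there are none. For $\mu_m<\mu<\mu_{m-1}$, the wells percolate with $m$ hops but not with fewer.

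**Theorem 1.** *Let $I\subset(\mu_m,\mu_{m-1})$ be a compact interval and let $s>0$ be sufficiently small. For sufficiently small $J$ and $U$ the following hold.*

*(a) If $U\le cJ^{m/2}$, then $\liminf_L f_c\ge c$ for all $\mu\in I$ and every $|w|\le s$.*

*(b) For every $|w|\le s$, including $w=0$,*

$$\limsup_L\int_I f_c^2\,d\mu\le C\Big(J+\frac{J^{m/2}}{U}\Big).$$

*(c) Let $\eta>0$. For almost every $w$ in Eq. (2) there is $U_0>0$ with the following property. If $U<U_0$ and $J^{m/2}\le U^{1+\eta}$, then for all $\mu\in I$ and all $\Phi_0$ we have $f_c\to0$ and*

$$\limsup_L\frac1{|\Lambda|}\sum_x\ \max_{y:\,d(x,y)\ge r}\rho_{xy}\le\frac CU\,e^{-r^b}\quad\text{for all }r. \tag{3}$$

*Here $d$ counts hops, and $b>0$ is a constant.*

Parts (a) and (b) fix the scale on which coherence is lost up to constant factors. Parts (a) and (c) apply to the same Hamiltonian and show a true phase transition at

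$$J_c=U^{2/m+o(1)}. \tag{4}$$

The interpretation is simple. A well holds of order $1/U$ atoms, so a link of $m$ hops has Josephson energy $J^m/U$, which competes with the charging energy $U$. The proofs must control what this estimate omits: nearly empty barriers, arbitrary offset charges, and resonant wells on all length scales.

The incoherent phase is a Bose glass. It is compressible and has no charge gap at almost every density, see Methods. By Eq. (3), its limiting momentum distribution is smooth, with no Bragg peaks. For $m\ge3$ it extends to $U\ll J$.

The thresholds obey

$$c\,k^{-2}\le\mu_k\le C\,k^{-2}. \tag{5}$$

The mean occupation $\bar n$ satisfies $U\bar n\asymp\mu^2$, so $m\asymp(U\bar n)^{-1/4}$. Moreover, only of order $\log M$ of the integers up to $M$ occur as values of $m$. The exponent in Eq. (4) therefore forms a staircase with increasingly large jumps in $m$.

At fixed small $J$ and fixed $U\bar n$, lowering $U$ takes the gas from the glass to the condensate. No criterion that depends only on $J$ and $U\bar n$, as Gross–Pitaevskii theory does, can therefore locate the boundary in deep lattices.

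## Percolative nature of the condensate

The same geometry determines how many atoms condense. Define

$$F_k(\mu)=\frac{\int_{P_k(\mu)}(\mu-\epsilon)_+\,u^{-1}\,d\Phi}{\int_{\mathcal O}(\mu-\epsilon)_+\,u^{-1}\,d\Phi}.$$

This is the Thomas–Fermi fraction of atoms on wells that belong to an infinite $k$-chain.

**Theorem 2.** *Let $w=0$, let $k\ge1$, and let $I\subset(0,\mu_0)$ be a compact interval. If $J\to0$ with $J^{(k+1)/2}\ll U\ll J^{k/2}$, then*

$$\limsup_L\int_I|f_c-F_k(\mu)|\,d\mu\longrightarrow0 .$$

As a function of $\ln U/\ln J$, the condensate fraction thus develops plateaus, and it can change only at half-integer or integer values of this ratio. Ref. [3] attributed the gradual loss of condensate to the trap. Theorem 2 gives a second mechanism that needs no trap: wherever $0<F_k<1$, a coherent network coexists with finite clusters of wells that do not join the condensate.

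## Conclusion

We have derived the weak-coupling phase boundary and condensate fraction of bosons on the eight-fold quasicrystal from a percolation problem for its wells. Since the occupied wells can now be imaged [7], that problem can be evaluated directly from experimental images.

The results have three limitations. They are asymptotic, with constants that we have not evaluated at the depths used in Ref. [3]. The model omits the longer-range tunnelling of the optical potential and takes all nearest-neighbour amplitudes to be of the same order. Finally, exact vanishing of $f_c$ is proved for almost every $w$, while for $w=0$ we obtain only part (b) and Theorem 2. We make no claim about dynamics.

## Methods

### Geometry of the wells

We use four standard facts [20].

- **(G1)** The hopping graph is planar, has degree at most 8, and $d(x,y)=\|x-y\|_1$. Indeed, sites correspond to the cells of a grid of four families of parallel lines, and a segment between two cells crosses exactly that many lines.
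- **(G2)** For $v\ne0$ we have $|r(v)||v^*|\ge1$, because the square of this product is the norm of a nonzero algebraic integer. Hence sites are uniformly discrete and $|\Phi_x-\Phi_y|\ge1/d(x,y)$.
- **(G3)** The $\Phi_x$ are equidistributed in $\mathcal O$. The points $r(v)$ with $v^*$ in a given disc are relatively dense, with a constant depending only on the radius of the disc.
- **(G4)** Multiplication by $\zeta^2$ rotates $r(v)$ and $v^*$ by right angles and preserves $\|v\|_1$. Multiplication by $\lambda^j$, with $\lambda=1+\sqrt2$, scales $v^*$ by $(-\lambda)^{-j}$ and maps unit steps to steps with $\|v\|_1\le\sqrt2\lambda^j$.

By (G2), one end of every step of a $k$-chain has $|\Phi|\ge1/(2k)$, which gives the lower bound in Eq. (5). Multiplying an infinite path of the tiling by $\lambda^j$ gives the upper bound.

If $\mu_m<\mu_{m-1}$, an infinite $m$-chain at a level just above $\mu_m$ contains a step with $\|v\|_1=m$ and $|v^*|\le C/m$. For $M\le m\le2M$, such steps lie in the region $|r(v)|\le2M$, $|v^*|\le C/M$. By (G2), this region contains a bounded number of lattice points. Conversely, Eq. (5) forces a value of $m$ in every interval $[M,CM]$. This proves the logarithmic count.

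Let $P_k^\ell(\mu)$ be the closed set of $\Phi$ from which a $k$-chain of $\ell$ steps starts. Only finitely many steps are available. Therefore $P_k^\ell(\mu)$ decreases to $P_k(\mu)$ as $\ell\to\infty$, and $P_k(\mu')$ decreases to $P_k(\mu)$ as $\mu'\downarrow\mu$. By compactness, $P_k^\ell(\mu)$ is empty for some $\ell$ if $\mu<\mu_k$. For $\mu''<\mu'<\mu_0$, the set $P_k(\mu')$ contains a neighbourhood of $P_k(\mu'')$.

**Lemma 1.** *Let $\mu''<\mu'<\mu_0$ and $P_k(\mu'')\ne\emptyset$. Call $x$ a well if $\epsilon(\Phi_x)\le\mu'$. There is a square grid in the plane, with a well $x_z$ within bounded distance of each grid point $z$, such that the wells at neighbouring grid points are joined by $k$-chains of wells of bounded length. Every site with $\Phi_x\in P_k(\mu'')$ is joined to some $x_z$ in the same way.*

*Proof.* Take an infinite $k$-chain at level $\mu''$. We claim that for every $D$ it has a finite piece whose extent in some direction exceeds its perpendicular extent by at least $D$.

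Suppose not, and let $T(a)$ be the least number of steps in a piece of diameter at least $a$. The ends of a minimal piece realise its diameter, which is below $a+k$. Thus $T(a)\le C(a+k)^2$ by uniform discreteness. The piece contains two points whose separation perpendicular to the line through its ends exceeds $a-D$. One of them is at least $(a-D)/2$ from both ends. Cutting there gives

$$T(a)\ge T(a-D)+T\big((a-D)/2\big).$$

Iteration yields $T(4a)\ge\lfloor2a/D\rfloor T(a)$. This growth is superpolynomial, a contradiction.

Let $\Pi$ be an elongated piece and $\Pi'$ its rotation by a right angle. By (G3) and (G4), there is $R$, independent of $D$, such that every point of the plane lies within $R$ of the centre of a translate of $\Pi$ consisting of wells. The same holds for $\Pi'$. Here the centre is that of the bounding rectangle.

Choose $D>6R+k$ and place translates of $\Pi$ and $\Pi'$ alternately on a grid of spacing $R$. Join consecutive wells of each translate by shortest paths. The curves at neighbouring grid points cross each other's bounding strips, so by planarity they share a vertex. That vertex is within $k/2$ hops of a well of each curve, so the two chains are linked by at most $k$ hops.

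Finally, these curves contain a circuit of bounded size around any site. An infinite chain from that site must cross the circuit within a bounded number of steps. ∎

### Local occupation bounds

From now on we subtract the ground-state energy, so that $H\ge0$. Put $N_x=(\mu-\epsilon_x)_+/U_x$.

**Lemma 2.** *On any finite set of sites and for every $x$,*

$$U(\hat n_x-N_x)^2\le C(H+U+J/U),\qquad U\hat n_x\le C(1+UH). \tag{6}$$

*Proof.* Let $e_x(n)$ be the single-site energy in Eq. (1). Completing the square gives $e_x(n)-\min e_x\ge\frac U4(n-N_x)^2-CU$. A trial state with definite $n_x$ shows that the ground-state energy is at most $\min e_x$ plus that of the system without $x$. Bounding the hopping at $x$ by occupations, we obtain

$$H\ge\tfrac U4(\hat n_x-N_x)^2-CU-CJ\sum_{d(x,y)\le1}\hat n_y.$$

In a given state, apply this at the site with the largest $\langle\hat n_y\rangle$. For small $J$ it gives $\max_y\langle\hat n_y\rangle\le C(1/U+\langle H\rangle)$. Substituting back proves the first inequality. The second follows from $U\hat n_x\le UN_x+1+U^2(\hat n_x-N_x)^2$. ∎

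Let $S_x$ be the shift defined by $a_x=S_x\sqrt{\hat n_x}$. Define an auxiliary operator $H_x$ by subtracting $\epsilon_x-\mu+U_x\hat n_x$ from $H$, and by replacing each hopping factor $\sqrt n$ between the levels $n$ and $n-1$ of site $x$ with $n/\sqrt{n+1}$.

**Lemma 3.** *If $\mu-\epsilon_x\ge c$ and $J,U$ are small, then*

$$H_x\ge-CU,\qquad \big\|(\hat n_x+1)^{-1/2}e^{-H_x}\big\|^2\le CU .$$

*Proof.* Let $E=\min(0,\inf\operatorname{spec}H_x)$ and $K=H_x-E\ge0$. The hopping factors change by at most one, so Lemma 2 gives $\pm(H_x-H)\le C(1+J/U+UH)$. Hence $H\le2K+C(1+J/U)$, and Eq. (6) holds with $K+1$ in place of $H$.

Choose functions of $\hat n_x$ with $\chi_1^2+\chi_2^2=1$ and Lipschitz constant $CU$, such that $\chi_1=1$ below $N_x/4$ and $\chi_1=0$ above $N_x/2$. We have

$$\sum_i\chi_iK\chi_i=K-\tfrac12\sum_i[\chi_i,[\chi_i,K]] .$$

The double commutators contain only hops at $x$, each multiplied by $O(U^2)$. By Eq. (6),

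$$\chi_1K\chi_1+\chi_2K\chi_2\le C(K+U).$$

Equation (6) also gives $K\ge c/U$ on the range of $\chi_1$. Thus $\chi_1^2\le CU(K+U)$, and so

$$(\hat n_x+1)^{-1}\le CU(K+1). \tag{7}$$

If $E<0$, take a normalised $\phi$ with $K\phi=0$. Then $\|\chi_1\phi\|^2\le CU^2$ and $\langle\chi_2\phi,K\chi_2\phi\rangle\le CU$.

On the range of $\chi_2$, compare $H_x$ with $S_x^\dagger HS_x\ge0$. Their diagonal parts differ by $-U_x$. Their hopping factors at $x$ differ by

$$\frac n{\sqrt{n+1}}-\sqrt{n-1}\le n^{-3/2}\le CU^{3/2},$$

while $\|a_y\phi\|\le CU^{-1/2}$ on the neighbouring sites. Hence $\langle\chi_2\phi,H_x\chi_2\phi\rangle\ge-CU$, which gives $E\ge-CU$. The norm bound now follows from Eq. (7). ∎

### Establishing long-range coherence

Use the wells of Lemma 1, with $\mu'+s<\mu$. Fix $\theta>0$, and let $X$ be the set of sites with $\Phi_x\in P_k(\mu'')$ in the central square of side $(1-\theta)L$. Put $\alpha=UJ^{-k/2}$.

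By the Perron–Frobenius theorem, every ground state is a mixture of vectors $\psi$ of fixed atom number with positive occupation amplitudes. We show that, for small $J$ and $\alpha$ and large $L$, there is a time $t$ such that

$$\Gamma_{xy}:=\langle\psi|S_ye^{-tH}S_x^\dagger|\psi\rangle\ge1-C\alpha\qquad\text{for all }x,y\in X. \tag{8}$$

*Random routes.* Ref. [13] constructs a nearest-neighbour process on $\mathbb Z$ with the following property. Given its past, the probability of being at any specified point $j$ steps later is at most $Cj^{-a}$, for some $a>1/2$. Two independent copies form a process $Y_j$ on $\mathbb Z^2$, with $Y_0=0$, for which the bound $Cj^{-2a}$ is summable.

Let $Y'$ be an independent copy, and let $V$ count the $j$ with $|Y_j-Y'_j|\le R$ for a fixed $R$. Given $Y'$ and any past of $Y$, the expected number of present and future such encounters is at most a constant $C_R$. Therefore $\mathbb EV^p\le p!\,C_R^p$, and

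$$\mathbb Ee^{\vartheta V}\le(1-\vartheta C_R)^{-1}\qquad(\vartheta C_R<1). \tag{9}$$

Join $x$ and $y$ to grid points $z$ and $z'$ by Lemma 1. Between them, visit the points

$$\Big\lfloor z+\frac{j}{2j_0}(z'-z)\Big\rfloor+Y_{\min(j,\,2j_0-j)},\qquad 0\le j\le2j_0,$$

in grid units, with $j_0=\lfloor c\theta L\rfloor$. The steps are bounded, and the route stays in $\Lambda$.

Each step consists of a bounded number of *crossings*. A crossing is a path of at most $k$ hops between two wells with no well in its interior. We give every step the same number of time slots, each of length $T=J^{-k/2}$. In a slot, a tracer atom either rests on a well or makes one crossing. Its first hop is uniform in $[T/3,2T/3]$, and its later waiting times are uniform in $[0,1]$.

Write $p(\gamma)$ for the probability density of the tracer path $\gamma$ given its route. The total duration $t$ is independent of $x$ and $y$. For two independent routes, the tracers can visit a common site in at most $C(V+1)$ slots.

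*Histories.* Expanding $e^{-tH}$ in the hopping gives an integral over histories $\omega$ with occupations $n(\tau)$. The weight is $e^{-\int D(n(\tau))d\tau}$, where $D$ is the diagonal part of $H$, times $J_{ij}\sqrt{n_i(n_j+1)}$ for each hop $i\to j$.

We refine the histories by treating atoms as distinguishable outside the wells. At each hop out of a site that is not a well, we record which atom leaves and divide the weight equally among the choices. The square roots at such a site multiply to $\sqrt{n(t)!/n(0)!}$ times the product of the occupations just before its departures. After refinement only the first factor remains.

A refined history, with weight $A(\omega)$, thus consists of well occupations and individual excursions through the barriers. Inserting an excursion changes no square root outside the wells.

Write $\gamma\subset\omega$ if the crossings of $\gamma$ are excursions of $\omega$, and let $\omega-\gamma$ be the history with the tracer removed. Set $A=0$ if an occupation becomes negative. Define

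$$f_0(\omega)=\psi(n(0)-\delta_x)\,A(\omega)\,\psi(n(t)-\delta_y),$$

$$f(\omega)=\mathbb E\sum_{\gamma\subset\omega}p(\gamma)\,\psi(n(0)-\delta_x)\,A(\omega-\gamma)\,\psi(n(t)-\delta_y),$$

where $\mathbb E$ averages over routes. Then $\int f_0=\Gamma_{xy}$ and $\int f=\langle\psi|e^{-tH}|\psi\rangle=1$. Also $f_0>0$ wherever $f>0$. By the Cauchy–Schwarz inequality,

$$\Gamma_{xy}\ge\Big(\int f^2/f_0\Big)^{-1}. \tag{10}$$

*Second moment.* The integral in Eq. (10) contains two tracers and the weight

$$A(\omega-\gamma)\,A(\omega-\gamma')/A(\omega).$$

In each slot, their excursions are either distinct or identical. Fix the tracers and sum over everything else.

Let $\nu$ be the occupations of $\omega$ with both tracers subtracted, except that only one is subtracted when they share a well or an excursion. Between tracer hops, $\nu$ evolves with the following generator.

| Position of the tracers | Generator |
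|---|---|
| Different sites | $H$ |
| Same barrier site $i$, distinct excursions | $H-U_i$ |
| Same excursion, at barrier site $i$ | $H-(\epsilon_i-\mu)-U_i\hat n_i$ |
| Same well $i$ | $H_i$ |

To verify the table, note that $D$ is a sum of single-site quadratics. For tracers at $i$ and $j$,

$$D(n-\delta_i)+D(n-\delta_j)-D(n)=D(n-\delta_i-\delta_j)-U_i\delta_{ij}.$$

In the last two rows we use instead

$$2D(\nu)-D(\nu+\delta_i)=D(\nu)-(\epsilon_i-\mu)-U_i\nu_i .$$

A hopping factor at a well with one tracer becomes $\sqrt{n-1}\sqrt n/\sqrt n=\sqrt\nu$. With two tracers it becomes $(n-1)/\sqrt n=\nu/\sqrt{\nu+1}$. Summing the barrier labels restores the ordinary boson factors there.

A hop of only one tracer contributes its amplitude in the history without the other tracer, divided by its amplitude in $\omega$. This ratio is at most one. The hop changes $\nu$ by at most a shift, so it acts as a contraction.

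A hop of a shared excursion leaves $\nu$ unchanged and contributes $1/J_{ij}$. It carries an additional factor $(\nu_i+1)^{-1/2}$ for each end $i$ that is a well.

Integrating the hop times slot by slot gives

$$\int f^2/f_0=\mathbb E\,\langle\psi|\cdots M_2M_1|\psi\rangle ,$$

with one operator $M$ per slot. If the tracers visit no common site in a slot, then $\|M\|\le1$. Otherwise there are two contributions.

- For distinct excursions, the hop times have total probability one and every generator is at least $-CU$. This contributes at most $e^{CUT}$.
- For a shared excursion, the hop times have weight $\int p^2\le3/T$. The hops give at most $J^{-k}$. The barrier evolution gives a constant, by Lemma 2. Both tracers rest on a common well for at least unit time before and after the crossing, so by Lemma 3 each end gives $C\sqrt U$. This contributes at most $CUJ^{-k}T^{-1}e^{CUT}$.

Since $UT=UJ^{-k}/T=\alpha$, we find $\|M\|\le e^{C\alpha}$. By Eq. (9),

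$$\int f^2/f_0\le\mathbb Ee^{C\alpha(V+1)}\le1+C'\alpha,$$

which proves Eq. (8).

*Condensation.* Put $N_X=\sum_{x\in X}N_x$. Using $e^{-tH}\le1$ and the commutator of the shifts,

$$\Big\|\sum_{x\in X}N_xS_x\psi\Big\|^2\ge(1-C\alpha)N_X^2-\sum_{x\in X}N_x^2 .$$

Lemma 2 gives $\|(\sqrt{N_x}\,a_x-N_xS_x)\psi\|\le C(\sqrt J+U)N_x$. Testing $\rho$ on the orbital $\sqrt{N_x/N_X}$ yields

$$\lambda_{\max}\ge\big(1-C(\alpha+\sqrt J)\big)N_X-o(|\Lambda|). \tag{11}$$

The orbital does not depend on $\psi$, so this also holds for mixtures.

Take $k=m$ and $\mu_m<\mu''<\mu'<\min I-s$. Then $P_m(\mu'')$ has interior points, so $N_X\ge c|\Lambda|/U$. The total atom number is at most $C|\Lambda|/U$. This proves Theorem 1(a).

### A correlation inequality

For a finite set $B$, let $H_B$ be the restriction of $H$ and define

$$G_B(y,x;t)=\frac{\operatorname{Tr}\,e^{-(\beta-t)H_B}a_y\,e^{-tH_B}a_x^\dagger}{\operatorname{Tr}\,e^{-\beta H_B}},\qquad 0\le t<\beta,$$

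extended periodically in $t$. It is nonnegative and symmetric in $x$ and $y$. The next proof adapts the switching idea [16] to soft-core bosons through a loop representation [21].

**Lemma 4.** *For $x\in B\subset\Lambda$ and $y\in\Lambda\setminus B$,*

$$G_\Lambda(y,x;t)\le\sum_{z\in B,\ z'\in\Lambda\setminus B}J_{zz'}\int_0^\beta G_\Lambda(y,z';t-\tau)\,G_B(z,x;\tau)\,d\tau .$$

*Proof.* Multiply both sides by the two partition functions. They become traces for two independent species: red atoms on $\Lambda$ and blue atoms on $B$.

At a site $i$ with total occupation $n$, the interaction energy is $\frac{U_i}2n(n-1)-U_in_{\rm red}n_{\rm blue}$. Work in first quantisation, with colour as an internal state. On symmetric wavefunctions, $n_{\rm red}n_{\rm blue}$ is the sum, over pairs at $i$, of the projector onto $(|{\rm red,blue}\rangle+|{\rm blue,red}\rangle)/\sqrt2$.

Expand in this term and in the hopping. We obtain diagrams of worldlines with a source at $(x,0)$, a sink at $(y,t)$, hops and two-body contacts. Each diagram has a nonnegative weight that does not depend on colours, multiplied by its number of admissible colourings. A colouring is admissible if blue lines stay in $B$ and, at each contact, the two incoming lines have different colours, as do the two outgoing lines.

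On the left-hand side, the source and sink are red. On the right-hand side, the source is blue, the sink is red, and one distinguished hop $z\to z'$ out of $B$ turns blue into red.

At every contact, pair the two incoming lines with each other, and likewise the two outgoing lines. This defines a trail from the source to the sink that depends only on the uncoloured diagram. In a colouring from the left-hand side, the trail runs forwards in time along red lines and backwards along blue ones. It must leave $B$, and it can do so only by a forward hop.

Exchange the colours on the trail up to its first exit, and distinguish that hop. The result is an admissible colouring for the right-hand side. The map is injective, which proves the inequality. ∎

### Bounding the condensate fraction

Let $E_B(N)$ be the lowest energy of $H_B$ with $N$ atoms. For $\delta\le1$, call $B$ *$\delta$-resonant* if the two lowest of these energies differ by at most $\delta$. Only $N\le C|B|/U$ can be involved.

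The largest minimiser $N_B(\mu)$ is nondecreasing in $\mu$. A $\delta$-resonance at $\mu$ implies

$$N_B(\mu+2\delta)-N_B(\mu-2\delta)\ge1. \tag{12}$$

Integrating, the resonant $\mu\in I$ have measure at most $C|B|\delta/U$.

If $B$ is not $\delta$-resonant, then $\int_0^\beta G_B(z,x;\tau)\,d\tau$ converges as $\beta\to\infty$ to

$$\chi_B(z,x)=\langle a_zH_B^{-1}a_x^\dagger\rangle+\langle a_x^\dagger H_B^{-1}a_z\rangle\le\frac C{U\delta}. \tag{13}$$

Here $H_B$ has ground-state energy zero, and we used Lemma 2.

Put $g(x,y)=\limsup_\beta\sup_tG_\Lambda(y,x;t)$, so that $\rho_{xy}\le g(x,y)$ for $x\neq y$. The Cauchy–Schwarz inequality and the convexity of $G_\Lambda(x,x;t)$ in $t$ give $g\le C/U$. Lemma 4 becomes

$$g(x,y)\le\sum_{z\in B,\ z'\notin B}\chi_B(z,x)\,J_{zz'}\,g(z',y). \tag{14}$$

Now fix $k\ge0$, $\ell$ and $\mu'>\max I+s$. Call $x$ a well if $\epsilon(\Phi_x)\le\mu'$. Consider a site $x$ with $\Phi_x\notin P_k^\ell(\mu')$, far from the boundary of $\Lambda$.

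If $x$ is not a well, take $B=\{x\}$. Then $\chi_B=1/(\epsilon_x-\mu)\le C$, and the coefficients in Eq. (14) sum to at most $CJ$.

If $x$ is a well, the wells linked to it by $k$-chains form a cluster of bounded size. Let $B$ consist of all sites within $k$ hops of this cluster. It contains no other wells, and every $z$ on its boundary is exactly $k$ hops from the cluster. Apply Lemma 4 inside $B$, integrated over time, to single barrier sites starting at $z$. After $k$ applications, symmetry and Eq. (13) give $\chi_B(z,x)\le CJ^k/(U\delta)$.

In both cases there is a constant $L_0$ such that, for $d(x,y)>L_0$,

$$g(x,y)\le C\Big(J+\frac{J^{k+1}}{U\delta}\Big)\max_{d(x,x')\le L_0}g(x',y), \tag{15}$$

unless $B$ is $\delta$-resonant.

Choose $\delta=J^{(k+1)/2}$ and integrate over $\mu$, using $g\le C/U$ on the resonant set. Let $\rho'$ be the restriction of $\rho$ to the sites with $\Phi_x\notin P_k^\ell(\mu')$. We have $\lambda_{\max}(\rho')^2\le\sum_{x,y}\rho_{xy}'^{\,2}$. Pairs that are close to each other or to the boundary contribute $o(|\Lambda|^2)$. Hence

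$$\limsup_L\int_I\Big(\frac{U\lambda_{\max}(\rho')}{|\Lambda|}\Big)^2d\mu\le C\Big(J+\frac{J^{(k+1)/2}}U\Big). \tag{16}$$

For $k=m-1$ and $\mu'<\mu_{m-1}$, choose $\ell$ so that $P_k^\ell(\mu')$ is empty. Then $\rho'=\rho$. By Lemma 2 the atom number is at least $c|\Lambda|/U$, and Theorem 1(b) follows.

### Excluding resonances on all scales

We now prove Theorem 1(c), keeping $k=m-1$ and the same $\mu'$, $\ell$ and $L_0$. Let $U_p=2^{-p}\le U<2U_p$. Define

$$\sigma=\min(\eta/2,1/m),\quad h=5+\lceil2/\sigma\rceil,\quad Q=\lceil7+15/\sigma\rceil,\quad A=Q(2h+8).$$

The scales are

$$L_j=A^jL_0,\qquad q_j=U_p^{\sigma2^j},\qquad\delta_j=U_pq_j,\qquad l_j=\big\lceil(\log_2q_j^{-1})^{1/3}\big\rceil,\qquad R_j=2^{l_j-4}.$$

As $p\to\infty$, uniformly in $j$, we have $R_j\ge L_{j+1}^2$. The quantities $L_j$, $R_j$ and $2^{l_j^2}$ are all $q_j^{-o(1)}$.

Write $B(x,r)$ for a ball in the hop distance. A site $x$ is *$0$-resonant* if some subset of $B(x,L_0)$ is $\delta_0$-resonant. For $j\ge1$, it is *$j$-resonant* if some $B(x,r)$ with $r\le L_j$ is $\delta_j$-resonant.

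**Lemma 5.** *For almost every $w$ and all sufficiently large $p$, the following holds for all $j$, $\Phi_0$, $\mu\in I$, $J\le1$ and $U\in[U_p,2U_p)$. No ball of radius $R_j$ contains $Q$ sites that are $j$-resonant and have mutual distances greater than $2L_j$.*

*Proof.* First fix all parameters and a ball of radius $2R_j$. By (G2), each function $\varphi(2^{l_j}\Phi-a)$ is nonzero on at most one site of this ball. Each site has one such function with value at least $1/4$.

Condition on all the other $\xi_{l,a}$. The site energies are then independent and uniform on intervals of length at least $s2^{-l_j^2}/2$. Shifting $\mu$ is equivalent to shifting all these energies. A shift by $4\delta$ changes their joint law on a set $B$ by at most $C|B|\delta2^{l_j^2}$ in total variation.

By Eq. (12), $B$ is therefore $3\delta_j$-resonant with conditional probability at most

$$C|B|^2\,2^{l_j^2}\,\delta_j/U_p=q_j^{1-o(1)} .$$

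For disjoint sets these events are conditionally independent. There are $q_j^{-o(1)}$ relevant choices of $Q$ disjoint sets.

Next vary the five parameters: $\mu$, $J$, $U$ and the two components of $\Phi$ at the centre of the ball. The set of sites in the ball changes only across $O(R_j^4)$ lines in $\mathcal O$, which form $O(R_j^8)$ cells. In each cell the relevant $E_B(N)$ are Lipschitz with constant $CL_j^4/U_p^2$.

A net of $q_j^{-5-15/\sigma-o(1)}$ points therefore approximates all these energies to within $\delta_j$. Any $\delta_j$-resonance gives a $3\delta_j$-resonance at a net point. The total probability of failure at $(p,j)$ is at most

$$q_j^{\,Q-5-15/\sigma-o(1)}\le q_j .$$

This is summable over $p$ and $j$, and the Borel–Cantelli lemma completes the proof. ∎

We claim that if $x$ is not $j$-resonant, $B(x,L_j)\subset\Lambda$ and $y\notin B(x,L_j)$, then

$$g(x,y)\le q_j\max_{x'\in B(x,L_j)}g(x',y). \tag{17}$$

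For $j=0$ this is Eq. (15), since $C(U^{2/m}+U^{2\eta-\sigma})\le q_0$ for small $U$.

Assume the claim for $j$, and let $x$ satisfy the hypotheses for $j+1$. By Lemma 5, the distances from $x$ to the $j$-resonant sites in $B(x,L_{j+1})$ lie in at most $Q-1$ intervals of length $4L_j$. The rest of $[0,L_{j+1}]$ contains an open interval of length $(2h+4)L_j$.

Choose an integer $r$ with $r+1$ nearest the middle of this interval. Apply Eqs. (13) and (14) to $B(x,r)$. Then apply Eq. (17) $h$ times, which keeps us within the resonance-free annulus. The total factor is at most

$$\frac{CL_{j+1}^2}{U_p\delta_{j+1}}\,q_j^h\le CL_{j+1}^2\,q_j^3\le q_{j+1}.$$

This completes the induction.

By Lemma 5, the fraction of $j$-resonant sites is at most $CL_j^2/R_j^2\le C/R_j$. For $L_j<r\le L_{j+1}$, the left-hand side of Eq. (3) is therefore at most $C(q_j+1/R_j)/U$. This gives Eq. (3) with $b=1/(3\log_2A)$.

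Finally, Eq. (3) and $\rho_{xy}\le C/U$ imply $\sum_{x,y}\rho_{xy}^2=o(|\Lambda|^2)$. Hence $f_c\to0$.

### Extraction of the condensate fraction

Lemma 2 gives, at every site,

$$U\langle\hat n_x\rangle=\frac{(\mu-\epsilon_x)_+}{u(\Phi_x)}+O(\sqrt J+U). \tag{18}$$

By (G3), atom numbers therefore converge to the integrals that define $F_k$.

For the lower bound in Theorem 2, take any $\mu'''<\mu''<\mu'<\mu$ with $P_k(\mu''')\neq\emptyset$. The set $P_k(\mu'')$ contains a neighbourhood of $P_k(\mu''')$. Apply Eq. (11) and let $L\to\infty$, then $J\to0$, then $\theta\to0$. The lower limit of $f_c$ is at least the Thomas–Fermi weight of $P_k(\mu''')$. If $P_k(\mu''')$ is empty, this bound is trivial.

The area of $P_k(\mu)$ is monotone in $\mu$, so it is continuous except at countably many points. Letting $\mu'''\uparrow\mu$ gives the lower bound $F_k(\mu)$ almost everywhere, and hence after integration.

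For the upper bound, divide $I$ into short intervals and choose $\mu'$ just above each one. Since $\rho$ is positive semidefinite, its largest eigenvalue is at most $\lambda_{\max}(\rho')$ plus the number of atoms on sites with $\Phi_x\in P_k^\ell(\mu')$. The first term is negligible by Eq. (16). The set $P_k^\ell(\mu')$ is closed, so the second is asymptotically bounded by its Thomas–Fermi weight. Let $\ell\to\infty$ and then refine the intervals. The weight tends to $F_k(\mu)$, and dominated convergence proves Theorem 2.

### Excluding Mott insulators

By Eq. (18), $U\bar n$ is close to a strictly increasing function of $\mu$, which for $w=0$ is of order $\mu^2$. The densities belonging to $I$ therefore fill an interval of length of order $1/U$. Our bounds are uniform over $\mu\in I$ and over ground states, so they cover every density in the interior of this interval.

The ground-state energy per site is convex in $\bar n$. Its derivative $\mu(\bar n)$ is monotone, so it is continuous except at countably many densities and has a finite derivative almost everywhere. At almost every density, the charge gap thus vanishes and the compressibility $(d\mu/d\bar n)^{-1}$ is nonzero. Together with Eq. (3), this identifies the incoherent phase as a Bose glass.
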